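\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\eps{\varepsilon}
\newcommand\R{{\mathbf{R}}}
\newcommand\Ai{{\operatorname{Ai}}}
\newcommand\lin{{\operatorname{lin}}}
\newcommand\jb[1]{\langle #1 \rangle}
\numberwithin{equation}{section}

\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}
  \newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
  \newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[Failure of soliton resolution for quartic gKdV]{Failure of soliton resolution in the critical space for the quartic generalised Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the quartic generalised KdV equation
$$ u_t + u_{xxx} + (u^4)_x = 0 $$
has a non-zero self-similar solution with zero initial data, and that there are solutions with smooth compactly supported data which converge to it as $t \to +\infty$. These solutions decay like $t^{-2/9}$, produce no solitons, and have critical norm growing like $\sqrt{\log t}$. Thus the decomposition into solitons and radiation in $\dot H^{-1/6}_x(\R)$, proved near the soliton by Tao \cite{tao} and by Koch and Marzuola \cite{km}, is false for large data. We also obtain that uniqueness and continuous dependence both fail in $H^s_x(\R)$ for every $s<-1/6$.
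\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with large real-valued solutions to the quartic generalised KdV (gKdV) Cauchy problem
\begin{equation}\label{gkdv}
u_t + u_{xxx} + (u^4)_x = 0; \quad u(0,x) = u_0(x),
\end{equation}
where $u: \R \times \R \to \R$. The equation has the scaling symmetry
\begin{equation}\label{scaling}
u(t,x) \mapsto \lambda^{2/3} u(\lambda^3 t, \lambda x),
\end{equation}
which singles out $\dot H^{-1/6}_x(\R)$ as the critical Sobolev space.

Local wellposedness in $H^s_x$ is due to Kenig, Ponce, and Vega \cite{kpv} for $s \geq 1/12$ and to Gr\"unrock \cite{gruenrock} for $s>-1/6$. The critical space itself was reached by Tao \cite{tao}. Solutions are global for $s \geq 0$ by conservation of mass, and for $s>-1/24$ by work of Correia \cite{correia}. Below the critical index, solitons can be used in the manner of \cite{bkpsv} to show that the flow is not uniformly continuous.

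The solitons in question are the rescalings and translates of $Q(x-t)$, where
$$ Q(x) := \left( \frac{5}{2\cosh^2(\frac32 x)} \right)^{1/3}. $$
Let us say that a solution \emph{resolves} if there are an integer $J \geq 0$, functions $\lambda_j(t)>0$ and $x_j(t)$, and $u_+ \in \dot H^{-1/6}_x$ such that
\begin{equation}\label{resolve}
\Bigl\| u(t) - \sum_{j=1}^J \frac{1}{\lambda_j(t)^{2/3}} Q\Bigl( \frac{x-x_j(t)}{\lambda_j(t)} \Bigr) - e^{-t\partial_{xxx}} u_+ \Bigr\|_{\dot H^{-1/6}_x} \to 0
\end{equation}
as $t \to +\infty$. Tao \cite{tao} proved \eqref{resolve} with $J=0$ for small data. Building on the asymptotic stability theory of Martel and Merle \cite{mm}, he also proved it with $J=1$ for data close to $Q$ in $H^1_x \cap \dot H^{-1/6}_x$. Koch and Marzuola \cite{km} removed the $H^1_x$ hypothesis, and C\^ote \cite{cote} constructed solutions with prescribed solitons and radiation.

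These results lead one to ask whether every solution with, say, Schwartz data resolves. This is the soliton resolution conjecture (see \cite{tao-survey} for a general discussion), posed for all data and in the topology of \cite{tao}, \cite{km}. We show that the answer is no. Besides solitons and free waves, the equation has a third kind of asymptotic state, which is the following.

\begin{theorem}[Self-similar solution with zero data]\label{main}
There is a smooth function $V: \R \to \R$, not identically zero, such that
$$ U(t,x) := \begin{cases} (3t)^{-2/9}\, V\bigl( x/(3t)^{1/3} \bigr) & t>0,\\ 0 & t \leq 0 \end{cases} $$
solves $U_t+U_{xxx}+(U^4)_x=0$ classically for $t>0$, and in the sense of distributions on $\R \times \R$. We have $U \in C_t(\R; H^s_x)$ for every $s<-1/6$, and $U \in L^4_{t,x}([-T,T] \times \R)$ for every $T>0$. Furthermore $|V(y)| \lesssim \jb{y}^{-3/10}$, and
$$ \gamma := \lim_{|\xi| \to \infty} |\xi|^{1/3} |\hat V(\xi)| $$
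exists and is strictly positive.
\end{theorem}

The solution $U$ has infinite mass. Our main result is that it nevertheless governs the long-time behaviour of some smooth, localised solutions. Write $\tilde U(t) := U(t+\frac13)$, so that $\tilde U(0)=V$.

\begin{theorem}[Failure of resolution]\label{main2}
Let $0<\sigma<1/6$. There is a real-valued $u_0 \in C^\infty_c(\R)$ whose global solution $u$ has the following properties as $t \to +\infty$.
\begin{itemize}
\item[(i)] (Self-similar decay) We have
$$ \| u(t) - \tilde U(t) \|_{L^\infty_x} \lesssim t^{-1/2+\sigma}. $$
In particular $t^{2/9} \|u(t)\|_{L^\infty_x}$ tends to a finite non-zero limit.
\item[(ii)] (Asymptotics in the critical space) There is $f_+ \in \dot H^{-1/6}_x$ such that
$$ \bigl\| u(t) - \bigl( \tilde U(t) - e^{-t\partial_{xxx}} V \bigr) - e^{-t\partial_{xxx}} f_+ \bigr\|_{\dot H^{-1/6}_x} \to 0. $$
\item[(iii)] (Growth of the critical norm) We have
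$$ \|u(t)\|_{\dot H^{-1/6}_x} = \gamma \sqrt{\frac{\log t}{3\pi}} + O(1). $$
In particular, $u$ does not resolve.
\item[(iv)] (Radiation) $e^{t\partial_{xxx}} u(t)$ converges in $L^2_x$, and the limit does not lie in $\dot H^{-1/6}_x$.
\end{itemize}
Moreover, this behaviour has finite codimension in the following sense. There are a finite-dimensional space $F \subset C^\infty_c(\R)$ and a non-empty open set $\mathcal U$ of mean zero Schwartz functions such that, for every $f \in \mathcal U$, some $u_0 \in f+F$ obeys \textup{(i)--(iv)}.
\end{theorem}

The last assertion of (iii) holds because all solitons have the same critical norm, so that \eqref{resolve} forces $\|u(t)\|_{\dot H^{-1/6}_x}$ to stay bounded for large $t$.

Theorem \ref{main} shows that uniqueness fails in $C_t H^s_x$ for every $s<-1/6$. Rescaling Theorem \ref{main2} shows that this cannot be repaired by admitting only limits of smooth solutions.

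\begin{corollary}[Ill-posedness below the critical regularity]\label{ill}
There are solutions $u_n$ of \eqref{gkdv} with $u_n(0) \in C^\infty_c(\R)$ such that $u_n(0)$ is bounded in $\dot H^{-1/6}_x$, and $u_n(0) \to 0$ in $H^s_x$ for all $s<-1/6$ and in $L^q_x$ for all $1 \leq q<3/2$, while for every $t>0$
$$ \|u_n(t)-U(t)\|_{L^\infty_x} \to 0 \quad \hbox{and} \quad \|u_n(t)\|_{\dot H^{-1/6}_x} \to \infty. $$
\end{corollary}

\begin{proof}
Take $u_n(t,x) := n^{2/3} u(n^3t,nx)$, with $u$ as in Theorem \ref{main2}. The claims about the data follow from scaling. By (i), $u_n(t)-U(t+\frac{1}{3n^3})$ is $O_t(n^{-5/6+3\sigma})$ in $L^\infty_x$, and $U$ is continuous in $L^\infty_x$ for $t>0$. The last claim follows from (iii).
\end{proof}

Thus the flow on smooth data has no continuous extension to $H^s_x$ for any $s<-1/6$, even as a map into distributions. At $s=-1/6$ it is not weakly continuous, and it does not map bounded sets to bounded sets.

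\begin{remark}
Theorem \ref{main2} does not contradict the weaker forms of the conjecture in which the error is only measured in $L^2_x$ or $H^1_x$, or in which the data are assumed generic; we do not address these. We expect $U$ to lie on a threshold between scattering and the creation of a soliton, but we do not prove this.
\end{remark}

\begin{remark}
Data which are small in a weighted Sobolev space give solutions that decay at the linear rate $t^{-1/3}$; see Hayashi and Naumkin \cite{hn} and Segata \cite{segata}. By \eqref{scaling}, the slower decay in Theorem \ref{main2} occurs for $C^\infty_c$ data that are arbitrarily small in any fixed $H^k_x$. So the smallness of the critical norm in the small data theory of \cite{tao} is needed for more than the exclusion of small solitons.
\end{remark}

\begin{remark}
The closest earlier result that we know of is due to Masaki and Segata \cite{ms}. For a range of mass-subcritical nonlinearities $|u|^{2\alpha}u$ they used concentration compactness to produce a minimal non-scattering solution, and showed that it is smaller than the soliton; see \cite{masaki} for the Schr\"odinger analogue. That method does not identify the asymptotic behaviour of the solution. The profile equation for gKdV was studied by Bona and Weissler \cite{bw}, and self-similar solutions of \eqref{gkdv} were constructed in \cite{mvw}, \cite{cps}. To our knowledge none was known with zero data. The model for Theorem \ref{main} is the theorem of Haraux and Weissler \cite{hw} for the semilinear heat equation.
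\end{remark}

\begin{remark}
It follows from the proof that $U$ lies in $L^q_{t,x}([0,T] \times \R)$ for $4 \leq q<6$, and is bounded in the Besov space $\dot B^{-1/6}_{2,\infty}$. It thus just misses the Strichartz space $L^6_{t,x}$ of \cite{tao}, and is a large element of the space in which \cite{km} treat small data. For the KdV equation, a discontinuity like that in Corollary \ref{ill} was obtained for $s<-1$ by Molinet \cite{molinet} using the Miura transform. Non-unique weak solutions of periodic gKdV equations were constructed by convex integration in \cite{gmpr}.
\end{remark}

We prove Theorem \ref{main} in Section \ref{profile-sec} by shooting. The profile equation is of third order and has no maximum principle. However, because $u^4 \geq 0$, it has a monotone quantity whose limit detects the initial data, and a second monotone quantity forces the first to change sign for large solutions.

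Theorem \ref{main2} is proved in Section \ref{main2-sec}, using the linear theory of Section \ref{linear-sec} and two estimates whose proofs are postponed to Section \ref{estimates-sec}. The difficulty is that $V$ is large, and that its distance from every smooth datum is infinite in both $L^2_x$ and $\dot H^{-1/6}_x$. We therefore measure the perturbation in the supercritical space $\dot H^{-1}_x$. There the linearised flow in self-similar variables is a strict contraction up to a compact operator, so no information on its eigenvalues is needed. Pointwise control is recovered from the scaling vector field of \cite{hn} and the conservation of mass; the mass grows in self-similar variables, but slowly enough. The finitely many unstable modes are removed with Brouwer's theorem, a device familiar from \cite{bk}, \cite{cmm}.

\section{Notation}\label{notation-sec}

Functions are real-valued unless they are Fourier transforms. We write $X \lesssim Y$ or $X=O(Y)$ when $|X| \leq CY$, and $X \sim Y$ when $X \lesssim Y \lesssim X$; subscripts indicate dependence of the constant on a parameter. We set $\jb{y} := (1+y^2)^{1/2}$. An unlabelled norm $\|\cdot\|$ is the norm of $L^2(\R)$, or the operator norm on that space. Our Fourier conventions are
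$$ \hat f(\xi) := \int_\R e^{-ix\xi} f(x)\,dx, \qquad \|f\|_{\dot H^s}^2 := \frac{1}{2\pi} \int_\R |\xi|^{2s} |\hat f(\xi)|^2\,d\xi, $$
and $e^{-t\partial_{xxx}}$ is the Fourier multiplier with symbol $e^{it\xi^3}$.

We use the following classical facts about \eqref{gkdv}; see \cite{kato}, \cite{kpv}. Real Schwartz data give a unique global solution, which is smooth in time with values in the Schwartz class and conserves $\int u$ and $\int u^2$. On bounded time intervals it depends continuously on the data in each $H^k_x$, $k \geq 1$.

Suppose in addition that $\int u_0=0$. Then $\varphi := \int_x^\infty u$ is Schwartz and solves $\varphi_t+\varphi_{xxx}=u^4$. By Duhamel's formula, $\varphi(t) \in L^2_x$ depends continuously on $\varphi(0) \in H^2_x$. We introduce the self-similar variables
$$ \ell := (1+3t)^{1/3}, \quad \tau := \log \ell, \quad y := x/\ell, $$
$$ u(t,x) = \ell^{-2/3} v(\tau,y), \quad \varphi(t,x) = \ell^{1/3} w(\tau,y). $$
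Then $dt=\ell^3\,d\tau$, and \eqref{gkdv} becomes
\begin{equation}\label{weq}
w_\tau = Lw + v^4, \quad v = -w_y, \qquad L := -\partial_{yyy} + y\partial_y - \tfrac13.
\end{equation}
Conservation of mass reads
\begin{equation}\label{mass}
\|v(\tau)\| = e^{\tau/6} \|v(0)\|.
\end{equation}
The stationary solutions $(v,w)=(V,W)$ of \eqref{weq} are the solutions of the \emph{profile equation}
\begin{equation}\label{profile}
V'' - yV + V^4 = \tfrac13 W, \qquad W' = -V.
\end{equation}

\section{The self-similar profile}\label{profile-sec}

We begin with the two monotone quantities. Let
$$ \Omega(y) := \int_0^\infty k^{-2/3} e^{ky-k^3/3}\,dk. $$
This function and all its derivatives are positive, and an integration by parts gives $\Omega'''-y\Omega'=\frac13\Omega$. The ratio $\Omega'/\Omega$ tends to infinity as $y \to +\infty$, and
\begin{equation}\label{omega}
\Omega^{(j)}(-r) \sim r^{-j-1/3} \quad \hbox{for } r \geq 1,\ j=0,1,2.
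\end{equation}
For a solution of \eqref{profile}, define
\begin{align*}
B &:= \Omega'' V - \Omega' V' + \tfrac13 \Omega W,\\
H &:= \tfrac12 (V')^2 - \tfrac{y}{2} V^2 + \tfrac15 V^5 - \tfrac13 WV.
\end{align*}
Differentiating and using \eqref{profile}, we find
\begin{equation}\label{monotone}
B' = \Omega' V^4, \qquad H' = -\tfrac16 V^2.
\end{equation}
From \eqref{omega} we also have, at $y=-r \leq -1$,
\begin{equation}\label{wbound}
|W| \lesssim r^{1/3} |B| + r^{-1} |V'| + r^{-2} |V|.
\end{equation}
Informally, if $B$ tends to $b$ at $-\infty$ then $V$ has a non-oscillating tail proportional to $b|y|^{-2/3}$, and this tail is the initial datum of the self-similar solution. Our aim is to arrange that $b=0$.

If the term $V^4$ is dropped, \eqref{profile} has the solution
$$ V_\lin(y) := c_0 \int_0^\infty s^{-2/3} \Ai(y+s)\,ds, \qquad W_\lin(y) := \int_y^\infty V_\lin, $$
as one sees from $\Ai''=y\Ai$. Take $c_0>0$. Then $V_\lin$, $-V_\lin'$, $W_\lin$ are positive for $y \geq 0$, and the asymptotics of the Airy function give
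\begin{equation}\label{airy}
-V_\lin' = (1+o(1)) \sqrt{y}\, V_\lin, \qquad V_\lin = (1+o(1)) \sqrt{y}\, W_\lin
\end{equation}
as $y \to +\infty$. For this linear solution $B$ is a positive constant, and we choose $c_0$ so that the constant is $1$.

\begin{lemma}[Solutions decaying to the right]\label{right}
There is $Y_0 \geq 1$ with the following property. For each $a>0$ there is a solution $(V_a,W_a)$ of \eqref{profile} on a maximal interval $(y_a,+\infty)$, depending continuously on $a$, such that the three ratios
$$ \frac{V_a}{aV_\lin}, \quad \frac{V_a'}{aV_\lin'}, \quad \frac{W_a}{aW_\lin} $$
equal $1+O(1/y)$, and lie in $[\frac12,2]$, whenever $y \geq Y_0$ and $aV_\lin(y) \leq 1$.
\end{lemma}

\begin{proof}
In terms of $X := (yW,\sqrt{y}\,V,V')$, the equation is $X'=M(y)X-V^4e_3$, where the matrix $M(y)$ has norm at most $\sqrt y+1/y$ with respect to the maximum norm $|\cdot|$. Let $\mathcal M(y,s)$ be the propagator of $M$, and let $X_\lin$ correspond to $V_\lin$. By \eqref{airy}, each component of $X_\lin$ has size comparable to $\sqrt y\,V_\lin$ for large $y$.

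If $s \geq y \geq Y_0$ with $Y_0$ large, and $\Delta := \int_y^s \sqrt r\,dr$, then $\mathcal M(y,s)$ has norm at most $e^{3\Delta/2}$, while $V_\lin(s) \leq e^{-3\Delta/4} V_\lin(y)$. Hence
$$ \int_y^\infty |\mathcal M(y,s)e_3|\, V_\lin(s)^4\,ds \lesssim y^{-1/2} V_\lin(y)^4 \lesssim y^{-1} V_\lin(y)^3 |X_\lin(y)|. $$
Suppose that $Y \geq Y_0$ and $aV_\lin(Y) \leq 1$. After enlarging $Y_0$, the right-hand side of
$$ X(y) = aX_\lin(y) + \int_y^\infty \mathcal M(y,s) e_3 V(s)^4\,ds $$
is then a contraction on the ball of radius $2$ for the norm $\sup_{y \geq Y} |X|/(a|X_\lin|)$, and the fixed point obeys the stated bounds. Different choices of $Y$ give the same solution, by uniqueness. For $a$ in a bounded set we may use a single $Y$, and the contraction for $X/a$ depends continuously on $a$.
\end{proof}

For large $y$ the three terms in $B$ are positive, so $B_a(y) \to a$ as $y \to +\infty$. Clearly $H_a(y) \to 0$. Thus by \eqref{monotone}
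\begin{equation}\label{integrated}
B_a(y) = a - \int_y^\infty \Omega' V_a^4, \qquad H_a(y) = \frac16 \int_y^\infty V_a^2.
\end{equation}
Since $V_a$ cannot vanish on an interval, $B_a$ is strictly increasing.

Call $a$ \emph{admissible} if $B_a \geq 0$ on all of $(y_a,+\infty)$. By continuous dependence, the inadmissible values form an open set. If $a$ is admissible then $\int \Omega' V_a^4 \leq a$, so on any bounded interval \eqref{profile} is a linear system with an integrable forcing term. Hence $y_a=-\infty$.

\begin{lemma}[Trapping]\label{trap}
There are absolute constants $R_0,C_0 \geq 1$ with the following property. Suppose that $R \geq R_0$, that $-R>y_a$, and that
\begin{equation}\label{trap-hyp}
|V_a(-R)| < \tfrac12 R^{1/3}, \qquad D := H_a(-R)+C_0a^2 < \tfrac1{10} R^{5/3}.
\end{equation}
Then
$$ V_a'(y)^2 + |y| V_a(y)^2 \leq 3D\, (|y|/R)^{2/5} $$
for all $y \in (y_a,-R]$ with $B_a(y) \geq 0$.
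\end{lemma}

\begin{proof}
Write $r=-y$ and $K := \frac12 (V')^2+\frac r2 V^2$. Between $y$ and $-R$ we have $0 \leq B \leq a$, so \eqref{wbound} gives $|WV| \lesssim aK^{1/2}+r^{-3/2}K$. Thus $\frac13|WV| \leq \frac1{20}K+C_0a^2$ for suitable $R_0,C_0$. As long as $|V| \leq \frac12 r^{1/3}$ we also have $\frac15|V|^5 \leq \frac1{20}K$, and therefore
$$ K \leq \tfrac{10}{9} (H+C_0a^2), \qquad \frac{dH}{dr} = \frac{V^2}{6} \leq \frac{K}{3r} \leq \frac{2}{5r} (H+C_0a^2). $$
It follows that $2K \leq \frac{20}{9} D (r/R)^{2/5}$. By \eqref{trap-hyp} this gives $V^2 \leq \frac29 r^{2/3}$, which is a strict improvement on $|V| \leq \frac12 r^{1/3}$. The claim follows by continuity.
\end{proof}

\begin{lemma}[Shooting]\label{shoot}
All sufficiently small $a>0$ are admissible, and all sufficiently large $a$ are inadmissible.
\end{lemma}

\begin{proof}
Let $a$ be small. By Lemma \ref{right} and Gronwall's inequality, $V_a,V_a',W_a$ are $O(a)$ on $[-R_0,Y_0]$, and $B_a(-R_0)=a-O(a^4)$. Lemma \ref{trap} applies with $R=R_0$ and $D=O(a^2)$, so $|V_a| \lesssim a|y|^{-3/10}$ for $y \leq -R_0$ as long as $B_a \geq 0$. By \eqref{omega} and \eqref{integrated} we then have $B_a \geq a-O(a^4)>0$. Thus $B_a$ never reaches zero.

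Now let $a$ be large, and suppose for contradiction that it is admissible. Define $Y$ by $aV_\lin(Y)=1$ and $Y \geq Y_0$, so that $Y$ is large. Dropping the subscript $a$, we have $V>0$ on $[Y,\infty)$, and by \eqref{airy}
$$ V(Y) \sim 1, \qquad W(Y) \sim H(Y) \sim Y^{-1/2}. $$
Let $I=(y_1,Y]$ be the largest such interval in $[Y-1,Y]$ on which $V>0$, and let $m := \sup_I V \gtrsim 1$. On $I$ we have $0<W \lesssim m$ and $Y^{-1/2} \lesssim H \lesssim m^2$. The definition of $H$ says that
\begin{equation}\label{vprime}
(V')^2 = 2H + yV^2 - \tfrac25 V^5 + \tfrac23 WV.
\end{equation}
Hence $m^5 \lesssim Ym^2$. Thus $V,W \lesssim Y^{1/3}$ and $|V'| \lesssim Y^{5/6}$ on $I$.

At points of $I$ where $V^3 \leq 2Y$, \eqref{vprime} gives $(V')^2 \gtrsim Y^{-1/2}+YV^2$. At points where $V^3 \geq 2Y$, \eqref{profile} gives $-V'' \geq \frac12V^4-\frac13W \gtrsim Y^{4/3}$. So every critical point of $V$ in $I$ is a strict local maximum, and there is at most one. The set where $V^3 \geq 2Y$ is therefore an interval, of length $O(Y^{5/6-4/3})$. The rest of $I$ has measure
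$$ \lesssim \int_0^{(2Y)^{1/3}} \frac{ds}{(Y^{-1/2}+Ys^2)^{1/2}} \lesssim Y^{-1/2} \log Y. $$
We conclude that $|I|<1$, and so $V(y_1)=0$.

By \eqref{vprime}, $V'(y_1)=\sqrt{2H(y_1)}$. By Cauchy-Schwarz and \eqref{integrated},
$$ W(y_1) \leq W(Y) + \sqrt{6H(y_1)} \lesssim \sqrt{H(y_1)}. $$
Therefore
$$ B(y_1) \leq \bigl( -\sqrt2\, \Omega'(y_1) + O(\Omega(y_1)) \bigr) \sqrt{H(y_1)}, $$
which is negative for large $Y$. This is a contradiction.
\end{proof}

\begin{proposition}[Existence of the profile]\label{exist}
There is a non-zero solution $(V,W)$ of \eqref{profile} on $\R$, with $V,V',W$ rapidly decreasing as $y \to +\infty$, such that
\begin{equation}\label{decay}
|V| + \jb{y}^{-1/2} |V'| \lesssim \jb{y}^{-3/10}, \qquad |W| \lesssim \jb{y}^{-4/5}.
\end{equation}
\end{proposition}

\begin{proof}
Let $a_*$ be the infimum of the inadmissible values. By Lemma \ref{shoot}, $0<a_*<\infty$, and $a_*$ is admissible because the inadmissible set is open. Let $(V,W) := (V_{a_*},W_{a_*})$.

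By \eqref{omega} and \eqref{integrated}, $\int_1^\infty r^{-4/3} V(-r)^4\,dr$ is finite. So $|V(-R)|<\frac12R^{1/3}$ for arbitrarily large $R$, and by Cauchy-Schwarz $H(-R)=O(R^{7/6})$. Thus \eqref{trap-hyp} holds for some $R \geq R_0$ when $a=a_*$. It then holds with the same $R$ for all $a$ near $a_*$. Lemma \ref{trap} gives the first bound in \eqref{decay}.

Now take inadmissible values $a_n \to a_*$, and let $z_n$ be the zero of $B_{a_n}$. Since $B_{a_*}>0$ everywhere, $z_n \to -\infty$. For fixed $r \geq R$ and large $n$, Lemma \ref{trap} gives
$$ B_{a_n}(-r) = \int_{z_n}^{-r} \Omega' V_{a_n}^4 \lesssim \int_r^\infty s^{-4/3-6/5}\,ds \lesssim r^{-23/15}, $$
with constants independent of $n$ and $r$. Letting $n \to \infty$ we obtain $0 \leq B_{a_*}(-r) \lesssim r^{-23/15}$. The second bound in \eqref{decay} now follows from \eqref{wbound}.
\end{proof}

We fix this profile for the rest of the paper, and allow constants to depend on it. Note that $W \in L^2$ and $V \in L^4$.

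\begin{lemma}[Fourier asymptotics]\label{fourier}
For $\xi>0$ we have $\hat V(\xi)=\xi^{-1/3} e^{i\xi^3/3} G(\xi)$, where
$$ G(\xi) = O(\xi^{4/3}), \qquad G(\xi) = G_\infty + O(\xi^{-1/2}) $$
for some complex number $G_\infty \neq 0$.
\end{lemma}

\begin{proof}
Taking Fourier transforms in $W'''-yW'+\frac13W=V^4$ gives, for $\xi>0$,
$$ \bigl( \xi^{4/3} e^{-i\xi^3/3} \hat W \bigr)' = \xi^{1/3} e^{-i\xi^3/3}\, \widehat{V^4}. $$
Since $\hat W \in L^2$ and $\xi^{-4/3}$ is not square integrable near $0$, the constant of integration vanishes. As $\hat V=-i\xi\hat W$, we obtain
$$ G(\xi) = -i \int_\R V(y)^4 \int_0^\xi k^{1/3} e^{-i(k^3/3+yk)}\,dk\,dy. $$
This gives the first bound. Let $1 \leq \xi \leq \xi' \leq 2\xi$. By van der Corput's lemma, the $k$ integral over $[\xi,\xi']$ is $O(\xi^{-1/6})$ for all $y$, and is $O(\xi^{-5/3})$ when $|y| \leq \xi^2/2$. By \eqref{decay}, the integral of $V^4$ over $|y|>\xi^2/2$ is $O(\xi^{-2/5})$. Thus $G(\xi')-G(\xi)=O(\xi^{-17/30})$, and the second bound follows by dyadic summation.

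Suppose that $G_\infty=0$. Then $V \in L^2$, so by \eqref{integrated} $H$ tends to a limit $H_\infty>0$ at $-\infty$. By \eqref{decay} this means that $(V')^2+|y|V^2 \to 2H_\infty$. Using \eqref{profile}, we get
$$ (VV')' = (V')^2 - |y|V^2 + o(1) = 2H_\infty - 2|y|V^2 + o(1) $$
as $y \to -\infty$. Integrate this over $[-2R,-R]$. The left-hand side contributes $o(1)$ by \eqref{decay}. The right-hand side contributes $2H_\infty R+o(R)$, because $V \in L^2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{profile}, $U$ is a classical solution for $t>0$. By Lemma \ref{fourier}, $\gamma=|G_\infty|>0$, and $V \in \dot H^s$ for $-3/2<s<-1/6$. For such $s$ and $t>0$,
$$ \|U(t)\|_{\dot H^s_x} = (3t)^{-(s+1/6)/3} \|V\|_{\dot H^s}, \qquad \|U(t)\|_{L^4_x}^4 = (3t)^{-5/9} \|V\|_{L^4}^4. $$
The first quantity tends to zero as $t \to 0^+$, and the second is integrable near $t=0$. This gives the stated regularity. It also shows that no boundary term arises at $t=0$ in the weak formulation of the equation.
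\end{proof}

\section{Linearised evolution estimates}\label{linear-sec}

In this section we study the linear equation
\begin{equation}\label{linear}
z_\tau = Lz - qz_y
\end{equation}
on a time interval $[0,T]$, where $q \in L^\infty_\tau W^{1,\infty}_y$. In the variables $(t,x)$ this is the Airy equation with a first order term whose coefficient is bounded and Lipschitz in $x$, so the usual energy method applies\footnote{Existence is obtained by mollifying $q$ and the data. Uniqueness, continuity in time, and the identity \eqref{kato} are obtained by mollifying the solution in $x$; the commutator of the first order term with the mollifier tends to zero in $L^1_tL^2_x$ by Friedrichs' lemma.}. For each $f \in L^2$ there is a solution $z(\tau)=S_q(\tau)f$ in $C_\tau L^2_y$ with $z(0)=f$, and it is unique among distributional solutions in $L^\infty_\tau L^2_y$. It obeys the Kato identity \cite{kato}
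\begin{equation}\label{kato}
\frac{d}{d\tau} \int \rho z^2 = -3 \int \rho' z_y^2 - \frac53 \int \rho z^2 + \int \bigl( \rho'''-y\rho'+(\rho q)_y \bigr) z^2
\end{equation}
for $\rho=1$ and for $\rho=2+\tanh y$. In particular $z$ is bounded in $L^\infty_\tau L^2_y$ and in $L^2_\tau H^1_{y,\operatorname{loc}}$, with bounds depending only on $\|f\|$, $T$, and the norm of $q$.

The linearisation of \eqref{weq} at $W$ corresponds to $q_0 := 4V^3$, and we write $S := S_{q_0}$. By \eqref{decay}, $q_0$ and $q_0'$ tend to zero at infinity.

\begin{lemma}[Contraction up to compact errors]\label{compact}
Suppose that $q_n \to q_0$ in $L^\infty_\tau W^{1,\infty}_y$ on $[0,T]$, and that $f_n \to f$ weakly in $L^2$. Then
$$ \| S_{q_n}(T)f_n - S(T)f \|^2 - e^{-5T/3} \|f_n-f\|^2 \to 0. $$
\end{lemma}

\begin{proof}
Let $z_n := S_{q_n}(\tau)f_n$ and $z := S(\tau)f$. The $z_n$ are bounded in $L^\infty_\tau L^2_y \cap L^2_\tau H^1_{y,\operatorname{loc}}$, and their time derivatives are bounded in $L^\infty_\tau H^{-3}_{y,\operatorname{loc}}$. By the Aubin-Lions lemma and uniqueness, $z_n \to z$ locally in $L^2_{\tau,y}$, and $z_n(T) \to z(T)$ weakly. From \eqref{kato} with $\rho=1$,
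$$ e^{5T/3} \|z_n(T)\|^2 - \|f_n\|^2 = \int_0^T e^{5\tau/3} \int (q_n)_y z_n^2\,dy\,d\tau. $$
Since $(q_n)_y \to q_0'$ uniformly and $q_0'$ vanishes at infinity, the right-hand side converges to the same expression for $z$, which equals $e^{5T/3}\|z(T)\|^2-\|f\|^2$. Expanding the two squares in the statement and using weak convergence, we obtain the claim.
\end{proof}

\begin{proposition}[Exponential dichotomy]\label{dichotomy}
Let $0<\beta_0<5/6$. There are $\beta \in (\beta_0,5/6)$ and a finite rank projection $\Pi$ on $L^2$ commuting with $S(1)$, with range $E$, such that the following holds. For every $\kappa>0$ there are an integer $T \geq 1$ and $\delta_0>0$ such that $A := e^{\beta T}S(T)$ restricts to an invertible map $A_E$ on $E$,
$$ \|A(1-\Pi)\| \leq \kappa, \qquad \|A_E^{-1}\| \leq \kappa, $$
and
$$ \|e^{\beta T}S_q(T)-A\| \leq \kappa \quad \hbox{whenever } \|q-q_0\|_{L^\infty_\tau W^{1,\infty}_y} \leq \delta_0. $$
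\end{proposition}

\begin{proof}
Let $\pi_n$ be finite rank orthogonal projections increasing to the identity. Any bounded sequence $f_n$ with $\pi_nf_n=0$ converges weakly to zero, so Lemma \ref{compact} gives
$$ \limsup_{n \to \infty} \|S(1)(1-\pi_n)\| \leq e^{-5/6}. $$
By the analytic Fredholm theorem, the spectrum of the complexification of $S(1)$ in $\{|\lambda|>e^{-5/6}\}$ consists of isolated eigenvalues of finite algebraic multiplicity. Choose $\beta \in (\beta_0,5/6)$ so that no eigenvalue has modulus $e^{-\beta}$. Let $\Pi$ be the Riesz projection for $\{|\lambda|>e^{-\beta}\}$, which has finite rank and preserves real functions. By the spectral radius formula, the first two bounds hold for all large integers $T$. Fix such a $T$ with $3e^{(\beta-5/6)T} \leq \kappa$.

If the third bound failed for every $\delta_0$, we could find $q_n \to q_0$ and unit vectors $f_n$ with $\|(S_{q_n}(T)-S(T))f_n\|>3e^{-5T/6}$. We may assume that $f_n \to f$ weakly, and then $\limsup \|f_n-f\| \leq 1$. By Lemma \ref{compact}, both $S_{q_n}(T)f_n$ and $S(T)f_n$ lie within $e^{-5T/6}+o(1)$ of $S(T)f$. This is a contradiction.
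\end{proof}

\section{Proof of Theorem \ref{main2}}\label{main2-sec}

For a Schwartz solution $w$ of \eqref{weq}, we write
$$ \psi := w-W, \qquad h := v-V = -\psi_y, \qquad Z := w_\tau = Lw+v^4. $$
Thus $Z$ is, up to sign and normalisation, the antiderivative of the scaling vector field applied to $u$. Both $\psi$ and $Z$ solve equations of the form \eqref{linear}:
\begin{align}
Z = \psi_\tau &= L\psi - P\psi_y, \qquad P := v^3+v^2V+vV^2+V^3, \label{psi-eq}\\
Z_\tau &= LZ - 4v^3Z_y. \label{z-eq}
\end{align}
We measure $h$ in the norm
$$ \|h\|_* := \sup_y \jb{y}^{1/4} \bigl( |h| + \jb{y}^{-1/2}|h_y| \bigr). $$
By \eqref{decay}, $\|V\|_*$ is finite. So if $\|h\|_* \leq 1$, then for $q=P$ and for $q=4v^3$ we have
\begin{equation}\label{qbound}
|q| + \jb{y}^{-1/2}|q_y| \lesssim \jb{y}^{-3/4}, \qquad \|q-q_0\|_{W^{1,\infty}} \lesssim \|h\|_*.
\end{equation}

We need the following two estimates, which are proved in the next section. The first shows that $Z$ decays as fast as $\psi$ does.

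\begin{proposition}[Vector field estimate]\label{vector}
Let $0<\beta<5/6$, and suppose that $\|h(\tau)\|_* \leq 1$ for $0 \leq \tau \leq \tau_*$. Then
$$ \sup_{[0,\tau_*]} e^{\beta\tau} \|Z(\tau)\| \lesssim_\beta \|Z(0)\| + \sup_{[0,\tau_*]} e^{\beta\tau} \|\psi(\tau)\|. $$
\end{proposition}

The second is a fixed time estimate. It permits the mass to be large, provided that $\psi$ and $Z$ are correspondingly small.

\begin{proposition}[Pointwise estimate]\label{pointwise}
Let $0<\eps \leq 1$ and $K \geq 1$. Suppose that at some time
$$ \|h\|_* \leq 1, \qquad \|\psi\|+\|Z\| \leq K\eps, \qquad \|v\| \leq K\eps^{-2/3}. $$
Then at that time
$$ |h| + \jb{y}^{-1/2}|h_y| \lesssim_K \min\bigl( \eps,\ \eps^{1/6} \jb{y}^{-1/4} \bigr). $$
\end{proposition}

\subsection{The initial data}

Apply Proposition \ref{dichotomy} with $\beta_0=\frac56-3\sigma>\frac13$ to obtain $\beta$, $\Pi$, $E$. Since $C^\infty_c$ is dense in $L^2$ and $E$ is finite-dimensional, there is a linear map $\iota: E \to C^\infty_c$ with $\Pi\iota$ equal to the identity. Fix $\chi \in C^\infty_c((-2,2))$ equal to $1$ on $[-1,1]$. For a large $R$ to be chosen later, put
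$$ \eta := R^{-3/10}, \qquad W^R := \chi(y/R)W, \qquad N(g) := \sum_{j=0}^3 \sup_y \jb{y}^2 |g^{(j)}(y)|. $$
Fix any Schwartz function $g$ with $N(g)<\eta$. For $p$ in the closed unit ball of $E$, consider the solution of \eqref{weq} with data
\begin{equation}\label{data}
w(0) := W^R + g + \iota\bigl( \eta p - \Pi(W^R+g-W) \bigr).
\end{equation}
Then $\Pi\psi(0)=\eta p$. We claim that
\begin{equation}\label{initial}
\|\psi(0)\| + \|Z(0)\| \leq C_1\eta, \quad \|v(0)\| \leq C_1\eta^{-2/3}, \quad \|h(0)\|_* \leq C_1\eta^{1/6}
\end{equation}
for some $C_1 \geq 3$ independent of $R$, $g$, $p$.

Indeed, \eqref{decay} gives
$$ \|W^R-W\| \lesssim R^{-3/10}, \quad \|(W^R)'\| \lesssim R^{1/5}, \quad \|(W^R-W)'\|_* \lesssim R^{-1/20}. $$
The function $LW^R+((W^R)')^4$ vanishes outside $R \leq |y| \leq 2R$. In this region it is $O(R^{-4/5})$, since $LW=-V^4$ and the largest commutator terms have size $|W|$ and $R^{-1}|V'|$. So its $L^2$ norm is $O(\eta)$. This proves \eqref{initial} with $W^R$ in place of $w(0)$. Finally $N(w(0)-W^R) \lesssim \eta$, so the remaining terms in \eqref{data} change each quantity in \eqref{initial} by $O(\eta)$.

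\subsection{The bootstrap argument}

Choose $0<\kappa \leq 1/2$ with
\begin{equation}\label{kappa}
(2+\|\Pi\|)\, \kappa C_1 \leq 1,
\end{equation}
and let $T,\delta_0,A$ be given by Proposition \ref{dichotomy}. By \eqref{qbound}, we may fix $0<\delta \leq 1$ such that $\|h\|_* \leq \delta$ implies $\|P-q_0\|_{W^{1,\infty}} \leq \delta_0$. From now on constants may depend on all of these choices, but not on $R$. Define
$$ \eps(\tau) := \eta e^{-\beta\tau}, \qquad \psi_n := \psi(nT)/\eps(nT), \qquad e_n := \psi_{n+1}-A\psi_n. $$
As all our solutions are global, $\psi_n$ and $e_n$ are defined for every $n \geq 0$, and they depend continuously on $p$.

\begin{lemma}[Bootstrap]\label{bootstrap}
If $R$ is large enough, the following holds for every $n \geq 0$. Suppose that $\|\Pi\psi_k\| \leq 2$ for $0 \leq k \leq n$. Then $\|\Pi e_n\| \leq 1$, and for $0 \leq \tau \leq (n+1)T$
\begin{equation}\label{hbound}
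|h| + \jb{y}^{-1/2}|h_y| \lesssim \min\bigl( \eps(\tau),\ \eps(\tau)^{1/6} \jb{y}^{-1/4} \bigr),
\end{equation}
with a constant independent of $n$.
\end{lemma}

\begin{proof}
The norm $\|h(\tau)\|_*$ is continuous in $\tau$, and is less than $\delta$ at $\tau=0$ by \eqref{initial}. Let $\tau_* \leq (n+1)T$ be maximal such that $\|h\|_* \leq \delta$ on $[0,\tau_*]$.

We have $\|\psi_0\| \leq C_1$. Suppose that $\|\psi_k\| \leq C_1$ and $(k+1)T \leq \tau_*$. Applying Proposition \ref{dichotomy} to \eqref{psi-eq} on $[kT,(k+1)T]$ gives $\|e_k\| \leq \kappa C_1$. Hence by \eqref{kappa}
\begin{equation}\label{step}
\|\Pi e_k\| \leq 1, \qquad \|(1-\Pi)\psi_{k+1}\| \leq \kappa C_1 + (1+\|\Pi\|)\kappa C_1 \leq 1.
\end{equation}
If $k+1 \leq n$, it follows that $\|\psi_{k+1}\| \leq 3 \leq C_1$. By induction, $\|\psi_k\| \leq C_1$ for all $k \leq n$ with $kT \leq \tau_*$.

Using \eqref{kato} with $\rho=1$ at intermediate times, we deduce that $\|\psi(\tau)\| \lesssim \eps(\tau)$ on $[0,\tau_*]$. Proposition \ref{vector} and \eqref{initial} then give $\|Z(\tau)\| \lesssim \eps(\tau)$. Since $\beta>1/4$, \eqref{mass} and \eqref{initial} give
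$$ \|v(\tau)\| \lesssim \eta^{-2/3} e^{\tau/6} \leq \eps(\tau)^{-2/3}. $$
Thus Proposition \ref{pointwise} yields \eqref{hbound} on $[0,\tau_*]$. In particular $\|h\|_* \lesssim \eta^{1/6}$ there, which is less than $\delta/2$ for large $R$. Hence $\tau_*=(n+1)T$, and \eqref{step} holds for $k=n$.
\end{proof}

\subsection{Removing the unstable modes}

Fix $R$ as in Lemma \ref{bootstrap}. Let $\theta: [0,\infty) \to [0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
$$ \theta_n := \prod_{k=0}^n \theta(\|\Pi\psi_k\|), \qquad \Phi(p) := -\sum_{n=0}^\infty \theta_n A_E^{-n-1} \Pi e_n. $$
If $\theta_n \neq 0$ then Lemma \ref{bootstrap} applies, so the $n$th term has norm at most $2^{-n-1}$. Thus $\Phi$ is a continuous map from the closed unit ball of $E$ to itself. By Brouwer's theorem it has a fixed point $p$.

For this $p$ we claim that $\theta_n=1$ for all $n$. This holds for $n=0$, since $\Pi\psi_0=p$. Suppose that $\theta_0=\dots=\theta_n=1$. Iterating $\Pi\psi_{k+1}=A_E\Pi\psi_k+\Pi e_k$ and substituting $p=\Phi(p)$, we obtain
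$$ \Pi\psi_{n+1} = A_E^{n+1}p + \sum_{k=0}^n A_E^{n-k}\Pi e_k = -\sum_{k>n} \theta_k A_E^{n-k} \Pi e_k. $$
The right-hand side has norm at most $1$, so $\theta_{n+1}=1$. This proves the claim. By Lemma \ref{bootstrap}, \eqref{hbound} holds for all $\tau \geq 0$.

The datum $u_0=-w(0)'$ is compactly supported if $g=0$. For the last assertion of Theorem \ref{main2} we take
$$ \mathcal U := \{ -(W^R+g)': N(g)<\eta \}, \qquad F := \{ (\iota p)': p \in E \}. $$
It remains to deduce (i)--(iv) from \eqref{hbound}.

\subsection{Asymptotics}

Since $\tilde U(t,x)=\ell^{-2/3}V(y)$, \eqref{hbound} gives
$$ \|u(t)-\tilde U(t)\|_{L^\infty_x} \lesssim \ell^{-2/3-\beta} \lesssim t^{-2/9-\beta/3}. $$
As $\beta>\frac56-3\sigma$, this proves (i).

To prove (ii), we estimate $v^4-V^4=Ph$. Take a smooth dyadic partition of unity $1=\sum_\Lambda \chi_\Lambda$, with $\chi_\Lambda$ supported where $\jb{y} \sim \Lambda$ and $|\chi_\Lambda'| \lesssim \Lambda^{-1}$. Write $\mu_\Lambda := \min(\eps,\eps^{1/6}\Lambda^{-1/4})$, where $\eps=\eps(\tau)$. From \eqref{qbound} and \eqref{hbound},
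$$ \|\chi_\Lambda Ph\| \lesssim \Lambda^{-1/4} \mu_\Lambda, \qquad \|(\chi_\Lambda Ph)_y\| \lesssim \Lambda^{1/4} \mu_\Lambda. $$
Interpolating, and splitting the sum at $\Lambda=\eps^{-10/3}$, we obtain
$$ \|v^4-V^4\|_{\dot H^{5/6}} \lesssim \sum_\Lambda \Lambda^{1/6} \mu_\Lambda \lesssim \eps(\tau)^{4/9}. $$
Undoing the change of variables gives
$$ \int_0^\infty \|(u^4-\tilde U^4)_x\|_{\dot H^{-1/6}_x}\,dt = \int_0^\infty \|v^4-V^4\|_{\dot H^{5/6}}\,d\tau < \infty. $$
So the function
$$ f(t) := u_0 - \int_0^t e^{t'\partial_{xxx}} (u^4-\tilde U^4)_x(t')\,dt' $$
converges in $\dot H^{-1/6}_x$ to a limit $f_+$. By Duhamel's formula,
\begin{equation}\label{duhamel}
e^{t\partial_{xxx}} u(t) = \bigl( e^{t\partial_{xxx}} \tilde U(t) - V \bigr) + f(t),
\end{equation}
and (ii) follows.

By Lemma \ref{fourier}, the bracket in \eqref{duhamel} has Fourier transform
\begin{equation}\label{bracket}
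\xi^{-1/3} e^{i\xi^3/3} \bigl( G(\ell\xi)-G(\xi) \bigr)
\end{equation}
for $\xi>0$. Its squared $\dot H^{-1/6}_x$ norm is therefore
$$ \frac1\pi \int_0^\infty |G(\ell\xi)-G(\xi)|^2\, \frac{d\xi}{\xi} = \frac{\gamma^2}{\pi} \log \ell + O(1). $$
Here the ranges $\xi<1/\ell$ and $\xi>1$ contribute $O(1)$, and in between we have used $G(\ell\xi)-G(\xi)=G_\infty+O((\ell\xi)^{-1/2}+\xi^{4/3})$. Since $f(t)$ is bounded in $\dot H^{-1/6}_x$, this proves (iii).

Finally, $\|v\|_*$ is bounded. Splitting at $|y|=\ell$ and using \eqref{mass}, we have
$$ \|(v^4)_y\| \lesssim \|\jb{y}^{-1/4}v\| \lesssim (1+\tau)^{1/2} + \ell^{-1/4}\|v\| \lesssim_R (1+\tau)^{1/2}. $$
Hence
$$ \int_0^\infty \|(u^4)_x\|_{L^2_x}\,dt = \int_0^\infty e^{-\tau/6} \|(v^4)_y\|\,d\tau < \infty, $$
and $e^{t\partial_{xxx}}u(t)$ converges in $L^2_x$ to some $u_+$. By \eqref{duhamel} and \eqref{bracket},
$$ \hat u_+(\xi) = \hat f_+(\xi) + \xi^{-1/3} e^{i\xi^3/3} \bigl( G_\infty-G(\xi) \bigr) \quad \hbox{for } \xi>0. $$
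The last term is not square integrable against $\xi^{-1/3}\,d\xi$ near $0$. So $u_+ \notin \dot H^{-1/6}_x$, which proves (iv).

\section{Proof of estimates}\label{estimates-sec}

It remains to establish Propositions \ref{vector} and \ref{pointwise}.

\subsection{Proof of Proposition \ref{vector}}

Apply \eqref{kato} to \eqref{z-eq}, with $\rho=2+\tanh y$ and $q=4v^3$. Let $\mu := \frac56-\beta$. By \eqref{qbound}, the coefficient $\rho'''-y\rho'+(\rho q)_y$ is bounded, and is at most $\mu\rho$ outside a compact interval $I$ depending only on $\beta$. Since $\rho'$ is bounded below on $I$,
$$ \frac{d}{d\tau} \int \rho Z^2 + (2\beta+\mu) \int \rho Z^2 \leq -c \int_I Z_y^2 + C \int_I Z^2 $$
for some $c,C>0$ depending only on $\beta$.

The embedding $H^1(I) \subset L^2(I)$ is compact, so for every $\nu>0$
$$ \|Z\|_{L^2(I)}^2 \leq \nu \|Z_y\|_{L^2(I)}^2 + C_\nu \|Z\|_{H^{-3}(I)}^2. $$
By \eqref{psi-eq} we have $Z=L\psi-(P\psi)_y+P_y\psi$. Thus $\|Z\|_{H^{-3}(I)} \lesssim_\beta \|\psi\|$ by \eqref{qbound}. Taking $\nu=c/C$, we conclude that
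$$ \frac{d}{d\tau} \int \rho Z^2 + (2\beta+\mu) \int \rho Z^2 \leq C' \|\psi\|^2. $$
The claim now follows from Gronwall's inequality.

\subsection{Proof of Proposition \ref{pointwise}}

For $\Lambda=2,4,8,\dots$ let
$$ I_\Lambda := \{ \Lambda \leq |y| \leq 2\Lambda \}, \qquad \tilde I_\Lambda := \{ \Lambda/2 \leq |y| \leq 4\Lambda \}, $$
and let $I_1 := [-2,2]$, $\tilde I_1 := [-4,4]$. We write $\|\cdot\|_\Lambda$ for the norm of $L^2(\tilde I_\Lambda)$. We shall use the standard interpolation inequality
\begin{equation}\label{interp}
\|g'\|_\Lambda \lesssim \nu^{-1} \|g\|_\Lambda + \nu^{k-1} \|g^{(k)}\|_\Lambda \quad \hbox{for } 0<\nu \leq 1,\ k=2,3.
\end{equation}
We also need a localised Klainerman-Sobolev inequality for the Airy operator, of the type used in \cite{hn}, \cite{hg}.

\begin{lemma}\label{ks}
Suppose that $g''-yg=f$, and let $m := \|g\|_\Lambda$, $\phi := \|f\|_\Lambda$. Then
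$$ \sup_{I_\Lambda} \bigl( (g')^2+\Lambda g^2 \bigr) \lesssim m^2 + \Lambda^{1/2} m\phi + \Lambda^{-1/2} \phi^2. $$
\end{lemma}

\begin{proof}
For $\Lambda=1$ this is Sobolev embedding, so let $\Lambda \geq 2$. We have $\|g''\|_\Lambda \lesssim \Lambda m+\phi$. Thus \eqref{interp} with $\nu=\Lambda^{-1/2}$ gives $\|g'\|_\Lambda \lesssim \Lambda^{1/2}m+\Lambda^{-1/2}\phi$. The function $e := (g')^2-yg^2$ obeys $e'=2g'f-g^2$, so
$$ \sup_{I_\Lambda} |e| \lesssim \Lambda^{-1} \int_{I_\Lambda} |e| + \int_{I_\Lambda} |e'| \lesssim m^2 + \Lambda^{1/2}m\phi + \Lambda^{-1/2}\phi^2. $$
This proves the claim for $y<0$.

For $y>0$, let $\zeta$ be a cutoff adapted to $[\Lambda/2,4\Lambda]$ and equal to $1$ on $[\Lambda,2\Lambda]$. Multiplying the equation by $\zeta^2g$ gives
$$ \int \zeta^2 \bigl( (g')^2+yg^2 \bigr) = -\int \zeta^2 fg + \int (\zeta\zeta')' g^2 \lesssim m\phi + \Lambda^{-2}m^2. $$
By Sobolev embedding at the scale $\Lambda^{-1/2}$, on $[\Lambda,2\Lambda]$ we have
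$$ \Lambda g^2 \lesssim \Lambda^{1/2} \int_\Lambda^{2\Lambda} \bigl( (g')^2+\Lambda g^2 \bigr) \lesssim \Lambda^{1/2}m\phi+m^2. $$
The bound for $(g')^2=e+yg^2$ follows.
\end{proof}

Now we prove the proposition, allowing constants to depend on $K$. By \eqref{psi-eq},
$$ \psi''' = (y-P)\psi' - \tfrac13\psi - Z, $$
so $\|\psi'''\|_\Lambda \lesssim \Lambda\|\psi'\|_\Lambda+\eps$. Apply \eqref{interp} with $k=3$ and with $\nu$ a small multiple of $\Lambda^{-1/2}$. After absorbing a term, we obtain
$$ \|h\|_\Lambda = \|\psi'\|_\Lambda \lesssim \Lambda^{1/2}\eps. $$
The same equation can be written as
$$ h''-yh = Z + \tfrac13\psi - Ph, $$
and by \eqref{qbound} the right-hand side has $\|\cdot\|_\Lambda$ norm $O(\eps)$. Lemma \ref{ks} now gives
\begin{equation}\label{first}
(h')^2+\Lambda h^2 \lesssim \Lambda\eps^2 \quad \hbox{on } I_\Lambda.
\end{equation}
This is the first of the two claimed bounds.

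The second bound is equivalent to
\begin{equation}\label{second}
(h')^2+\Lambda h^2 \lesssim \Lambda^{1/2}\eps^{1/3} \quad \hbox{on } I_\Lambda.
\end{equation}
When $\Lambda \leq \eps^{-10/3}$, this follows from \eqref{first}. When $\Lambda>\eps^{-10/3}$, we estimate $V$ and $v$ separately. By \eqref{decay},
$$ (V')^2+\Lambda V^2 \lesssim \Lambda^{2/5} \leq \Lambda^{1/2}\eps^{1/3}. $$
For $v$ we use the equation
$$ v''-yv = Z + \tfrac13(\psi+W) - v^4. $$
Here $\|W\|_\Lambda \lesssim \Lambda^{-3/10} \leq \eps$, and $\|v^4\|_\Lambda \lesssim \Lambda^{-3/4}\|v\| \lesssim \eps$. So Lemma \ref{ks} applies with $m \lesssim \eps^{-2/3}$ and $\phi \lesssim \eps$, giving
$$ (v')^2+\Lambda v^2 \lesssim \eps^{-4/3} + \Lambda^{1/2}\eps^{1/3} \lesssim \Lambda^{1/2}\eps^{1/3}. $$
This proves \eqref{second}, and with it Proposition \ref{pointwise} and Theorem \ref{main2}.

\end{document}
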